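# Anderson localization in one dimension without moment or regularity assumptions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Anderson model on $\mathbb Z$, and on every strip, is localized for every non-constant i.i.d. potential. No moment and no regularity is assumed, and the eigenfunction correlator decays exponentially in expectation. The potentials need not be identically distributed. On $\mathbb Z$ we prove one inequality, with absolute constants, for all independent potentials. It also gives localization for unbounded deterministic backgrounds and for Bernoulli disorder decaying like $|n|^{-\alpha}$ with $\alpha<1/2$. The proof adapts the pairing of a random matrix product with its time reversal, which Benoist and Quint used to prove the central limit theorem for linear groups.

## 1. Introduction

Fix $W\ge1$. A *site* is a point $x=(j,i)\in\mathbb Z\times\{1,\dots,W\}$, and $j$ is its *layer*. We write $|x-y|$ for the distance between the layers of $x$ and $y$, and $\langle n\rangle=1+|n|$. Consider the self-adjoint operator

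$$(H\psi)_j=\psi_{j+1}+\psi_{j-1}+\big(A_j+\operatorname{diag}(V_{j,1},\dots,V_{j,W})\big)\psi_j$$

on $\ell^2(\mathbb Z;\mathbb C^W)$. The $A_j$ are deterministic real symmetric matrices and the $V_x$ are independent real random variables. The *line* is the case $W=1$, $A_j=0$. For an open interval $I$, the eigenfunction correlator is

$$Q_I(x,y)=\sup\{|\langle e_x,f(H)e_y\rangle| : f\text{ Borel},\ |f|\le \mathbf 1_I\},\qquad Q=Q_{\mathbb R}.$$

In particular, $Q(x,y)\ge\sup_t|\langle e_x,e^{-itH}e_y\rangle|$.

### 1.1 Previous results

For potentials with a bounded density, localization is classical [KS, AW]. For general laws, which may have atoms, the best results I know are the following.

* **I.i.d. potentials with a power moment.** Carmona, Klein and Martinelli [CKM] proved localization on the line when $\mathbb E|V|^\eta<\infty$ for some $\eta>0$. Klein, Lacroix and Speis [KLS] treated strips. Macera and Sodin [MS] proved almost sure bounds on $Q_I$ under the same moment condition. Ge and Zhao [GZ] proved exponential decay in expectation for bounded potentials on the line.
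* **Heavier tails.** Hurtado [H] proved spectral localization on the line when $\mathbb E(\log^+|V|)^p<\infty$ for some $p>11$. He presents this as the first weakening of the moment condition of [CKM] for general laws, and as a partial answer to a conjecture of Macera and Sodin.
* **Non-identical laws.** Gorodetski and Kleptsyn [GK] proved spectral and almost sure dynamical localization on the line for uniformly bounded potentials with variances bounded below. They expect an extension to unbounded potentials.
* **Decaying disorder.** Localization for an envelope $|n|^{-\alpha}$ with $\alpha<1/2$ is known under absolute continuity assumptions, or for almost every boundary condition [S, KiLS, BMT].

### 1.2 New results

Let $(V'_x)$ be an independent copy of $(V_x)$, and put $d_x=|V_x-V'_x|/2$. On the line, define

$$w_j=\mathbb E\big[\min(1,d_j,d_{j+1})^2\big],\qquad S(m,n)=S(n,m)=\sum_{m\le j<n}w_j\quad(m\le n).$$

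**Theorem 1 (the line).** *There are absolute constants $c,C>0$ such that, for every independent potential on the line and all $m,n\in\mathbb Z$,*

$$\mathbb E\,Q(m,n)\le C\,Z_m\,\langle m-n\rangle\, e^{-cS(m,n)},\qquad\text{where } Z_m=\sum_{p\in\mathbb Z}\langle m-p\rangle e^{-cS(m,p)}.$$

*If $Z_0<\infty$, then $H$ almost surely has pure point spectrum. If $\inf_j w_j>0$, then $\mathbb E\,Q(m,n)$ decays exponentially in $|m-n|$, and almost surely all eigenfunctions decay exponentially.*

**Theorem 2 (strips).** *Suppose there are $R,\delta,\rho>0$ such that $\|A_j\|\le R$ for all $j$ and*

$$\mathbb P\big(|V_x|\le R,\ |V'_x|\le R,\ d_x\ge\delta\big)\ge\rho\quad\text{for all }x.$$

*Then for every bounded open interval $I$ there are $C,\gamma>0$ such that*

$$\mathbb E\,Q_I(x,y)\le Ce^{-\gamma|x-y|}\quad\text{for all }x,y.$$

*Almost surely, $H$ has pure point spectrum and all its eigenfunctions decay exponentially.*

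Every non-constant i.i.d. potential satisfies the hypothesis of Theorem 2, and has $\inf_j w_j>0$ on the line. The moment condition is therefore removed entirely, both on the line and on strips. This includes laws with $\mathbb E\log^+|V|=\infty$.

**Corollary 3.** *On the line, let $V_n=U_n+\lambda\langle n\rangle^{-\alpha}\xi_n$. Here $(U_n)$ is any real sequence, $\lambda\neq0$, and the $\xi_n$ are i.i.d. and non-constant. The spectrum is almost surely pure point in each of the following cases.*

1. *$\alpha=0$. Moreover, $\mathbb E\,Q(m,n)\le C'\exp(-c'\min(1,\lambda^2)|m-n|)$, where $c'>0$ depends only on the law of $\xi_0$.*
2. *$0<\alpha<1/2$. Moreover, $\mathbb E\,Q(0,n)\le C'\exp(-c'|n|^{1-2\alpha})$ for some $c'>0$.*
3. *$\alpha=1/2$ and $|\lambda|$ is sufficiently large.*

*All constants are independent of $(U_n)$.*

*Proof.* Choose $\delta>0$ with $\rho:=\mathbb P(|\xi_0-\xi_1|\ge2\delta)>0$. Then $w_j\ge\rho^2\min\big(1,\lambda^2\delta^2(2+|j|)^{-2\alpha}\big)$. Apply Theorem 1. ∎

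The exponent $1/2$ is sharp. For $U=0$, bounded centred $\xi_n$ and $\alpha>1/2$, there is absolutely continuous spectrum [KiLS]. We do not identify the optimal decay rate, and we do not treat random hopping.

### 1.3 The method

Benoist and Quint [BQ] removed the exponential moment from the central limit theorem for matrix products by avoiding spectral gaps. They use the fact that the pairing $f(gv)$ can be computed by moving $v$ forward or by moving $f$ backward. With $\delta(v,f)=|f(v)|/(\|f\|\|v\|)$, this gives

$$\log\frac{\|gv\|}{\|v\|}-\log\frac{\|f\circ g\|}{\|f\|}=\log\delta(v,f\circ g)-\log\delta(gv,f).$$

Martingale large deviations show that the forward and backward directions rarely have a small pairing. They can then average the identity over the reversed walk, which reduces the norm cocycle to a martingale.

Here the pairing is the Wronskian, and an eigenfunction is a forward solution that is also a backward solution. Without moments, we cannot control the logarithm of the pairing at a prescribed place. We show instead that it is exponentially unlikely for the pairing to be small *throughout a window*. On that event, the direction of the eigenfunction is nearly predictable both from the left and from the right. This forces a large deviation of either a forward or a backward martingale with bounded increments (Sections 4 and 5).

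A second ingredient replaces discretization of the energy. A Hilbert space lemma sorts all relevant eigenfunctions into few classes, without any bound on the potential (Section 3).

Other ideas are borrowed as follows. The reduction to random signs is a Bernoulli decomposition, as in [AGKW]. Forward–backward martingale decompositions go back to Lyons and Zheng [LZ]. The moment-free exponential estimates of Gouëzel [G] and Péneau [P] for random products suggested that such bounds should hold. Section 6 uses a compactness argument in the style of Furstenberg and Kifer [FK], and Ledrappier's invariance principle [L].

We use Azuma's inequality throughout: martingale differences with $|\xi_i|\le a_i$ satisfy $\mathbb P(\sum\xi_i\ge t)\le\exp(-t^2/(2\sum a_i^2))$ for $t>0$.

## 2. Wronskians and coherent sets

### Random signs

Put $\bar V_x=(V_x+V'_x)/2$, and let $\varepsilon_x$ be independent fair signs, independent of $V$ and $V'$. The family $(\bar V_x+d_x\varepsilon_x)$ has the same law as $(V_x)$, and from now on we use it as the potential. We call $(\bar V,d)$ the *environment*.

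Fix an open interval $I$; for Theorem 1 take $I=\mathbb R$. Let $H_N$ be the restriction of $H$ to the layers $-N,\dots,N$. Its eigenfunctions are always taken real, normalized, and extended by zero. No constant below depends on $N$.

### The Wronskian

For $-N\le j<N$, the *cut* $j$ separates the layers $\le j$ from the layers $>j$. For an eigenfunction $\psi$, put $\Psi_j=(\psi_{j+1},\psi_j)\in\mathbb R^{2W}$. A solution that vanishes on two consecutive layers is zero, so $0<|\Psi_j|\le1$. Let

$$\omega\big((v_1,v_2),(v_1',v_2')\big)=v_1\cdot v_2'-v_2\cdot v_1'.$$

Fix the environment. Let $(\psi,E)$ and $(\psi',E')$ be eigenpairs of $H_N$ for sign configurations $\varepsilon$ and $\varepsilon'$. If these agree on layer $l$, the eigenvalue equations give

$$\omega(\Psi_l,\Psi'_l)-\omega(\Psi_{l-1},\Psi'_{l-1})=(E-E')\,\psi_l\cdot\psi'_l.$$

Summing from either end gives

$$\omega(\Psi_j,\Psi'_j)=\begin{cases}(E-E')\sum_{l\le j}\psi_l\cdot\psi'_l&\text{if }\varepsilon,\varepsilon'\text{ agree on all layers}\le j,\\[2pt] (E'-E)\sum_{l>j}\psi_l\cdot\psi'_l&\text{if }\varepsilon,\varepsilon'\text{ agree on all layers}>j.\end{cases}\tag{1}$$

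In both cases $|\omega(\Psi_j,\Psi'_j)|\le|E-E'|$.

### Gauges

For a cut $j$ and $\mu>0$, put

$$r_{j,\mu}(\psi)=\big(\mu|\psi_{j+1}|^2+\mu^{-1}|\psi_j|^2\big)^{1/2}.$$

By Cauchy–Schwarz,

$$|\omega(\Psi_j,\Psi'_j)|\le r_{j,\mu}(\psi)\,r_{j,\mu}(\psi').\tag{2}$$

We allow at most two values of $\mu$ at each cut, and call the allowed pairs $(j,\mu)$ *gauges*.

* For Theorem 1, we allow $\mu=D_{j+1}$ and $\mu=1/D_j$, where $D_j=\max(1,d_j)$.
* For Theorem 2, we allow only $\mu=1$.

The gauges do not depend on the signs. Let $r_{[a,b]}(\psi)$ be the minimum of $r_{j,\mu}(\psi)$ over all gauges with $a\le j\le b$.

**Definition.** Fix the environment, cuts $a\le b$, and $\kappa\in(0,1]$. A set $\mathcal C$ of sign configurations on the layers $a+1,\dots,b$ is *$\kappa$-coherent* if the following holds for some fixed choice of all other signs. Each $\varepsilon\in\mathcal C$ has an eigenpair $(\psi^\varepsilon,E^\varepsilon)$ of $H_N$ with $E^\varepsilon\in I$, and

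$$|E^\varepsilon-E^{\varepsilon'}|\le\kappa\; r_{[a,b]}(\psi^\varepsilon)\,r_{[a,b]}(\psi^{\varepsilon'})\qquad\text{for all }\varepsilon,\varepsilon'\in\mathcal C.\tag{3}$$

Let $\Delta_{a,b}(\kappa)$ be the largest probability, under fair signs, of a $\kappa$-coherent set. This is a semialgebraic, hence measurable, function of the environment.

## 3. Reduction to coherent sets

**Lemma 4 (clustering).** *Let $\tau,\kappa\in(0,1]$, and let $e$ be a unit vector in a real Hilbert space. Consider finitely many triples $(\phi_i,E_i,r_i)$ with $\|\phi_i\|\le1$, $|\langle\phi_i,e\rangle|\ge\tau$, $E_i\in\mathbb R$ and $r_i>0$. Suppose that*

$$|E_i-E_j|\,|\langle\phi_i,\phi_j\rangle|\le r_ir_j\quad\text{for all }i,j.$$

*Then the indices can be partitioned into at most $68\kappa^{-2}\tau^{-6}$ classes, within each of which $|E_i-E_j|\le\kappa r_ir_j$.*

*Proof.* Put $\eta=\kappa/2$. Among the indices not yet classified, choose $i$ with the smallest $r_i$, and call it a *leader*. Its class consists of all unclassified $j$ with $|E_j-E_i|\le\eta r_ir_j$. Repeat until no index remains. For $j,k$ in the class of $i$,

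$$|E_j-E_k|\le\eta r_i(r_j+r_k)\le\kappa r_jr_k.$$

It remains to count the leaders. Distinct leaders satisfy $|E_i-E_j|>\eta r_ir_j$. Put $M=2/\tau^2$, and call two distinct leaders *adjacent* if $|E_i-E_j|\le Mr_ir_j$.

Fix a leader $i$. For each adjacent $j$ with $r_j\ge r_i$, put $t_j=r_i^2/(E_j-E_i)$. Then $|t_j|<1/\eta$. For two such indices $j\neq k$,

$$|t_j-t_k|=\frac{r_i^2\,|E_j-E_k|}{|E_j-E_i|\,|E_k-E_i|}>\frac{\eta}{M^2}.$$

So there are at most $2M^2/\eta^2+1$ such $j$.

Now repeatedly select a remaining leader with the smallest $r$, and delete it together with its neighbours. Each step deletes at most $2M^2/\eta^2+2\le34\kappa^{-2}\tau^{-4}$ leaders. Suppose there are $n$ steps. The selected leaders are pairwise non-adjacent, so $|\langle\phi_i,\phi_j\rangle|\le\tau^2/2$ for any two of them. Change signs so that $\langle\phi_i,e\rangle\ge\tau$. Summing over the selected leaders,

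$$n^2\tau^2\le\Big\|\sum\phi_i\Big\|^2\le n+n^2\tau^2/2.$$

Hence $n\le2/\tau^2$, which proves the bound. ∎

Choose measurably an orthonormal eigenbasis of $H_N$, and set

$$K_N(x,y)=\sum_{\psi}\psi(x)^2\psi(y)^2\le1,$$

where the sum runs over the basis vectors with eigenvalue in $I$.

**Proposition 5.** *Let $x$ and $y$ lie in layers $m$ and $n$, where $-N\le m<n\le N$. Put $L=n-m$. For every $\ell\in[m,n-1]$ and $\kappa\in(0,1]$,*

$$\mathbb E K_N(x,y)\le138\Big(L\kappa^{-2}\,\mathbb E\big[\Delta_{m,\ell}(\kappa)+\Delta_{\ell,n-1}(\kappa)\big]\Big)^{1/4}.$$

*Proof.* Fix the environment and $\tau\in(0,1]$. Call $\varepsilon$ *bad* if some basis vector $\psi^\varepsilon$ with eigenvalue $E^\varepsilon\in I$ satisfies both $|\psi^\varepsilon(x)|\ge\tau$ and $|\psi^\varepsilon(y)|\ge\tau$. If $\varepsilon$ is not bad, then $K_N(x,y)\le2\tau^2$.

For each bad $\varepsilon$, choose such a vector, and choose a gauge $(k,\mu)$ that attains the minimum $r_\varepsilon:=r_{[m,n-1]}(\psi^\varepsilon)$. There are at most $2L$ possible gauges. Fix one, and consider only the bad configurations assigned to it.

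*Case $k\le\ell$.* Condition on all signs outside the layers $\ell+1,\dots,n-1$. The remaining configurations agree on all layers $\le k$. Let $\phi_\varepsilon$ be the restriction of $\psi^\varepsilon$ to those layers, which contain $x$. By (1) and (2), Lemma 4 applies to the triples $(\phi_\varepsilon,E^\varepsilon,r_\varepsilon)$ with $e=e_x$. Since $r_\varepsilon\le r_{[\ell,n-1]}(\psi^\varepsilon)$, each class is $\kappa$-coherent for the window $[\ell,n-1]$. These configurations therefore have conditional probability at most $68\kappa^{-2}\tau^{-6}\Delta_{\ell,n-1}(\kappa)$.

*Case $k>\ell$.* Condition on all signs outside the layers $m+1,\dots,\ell$. Restrict the eigenfunctions to the layers $>k$, which contain $y$, and take $e=e_y$. The same argument gives the bound $68\kappa^{-2}\tau^{-6}\Delta_{m,\ell}(\kappa)$.

Let $\Lambda$ be the quantity in the large parentheses in the statement. Summing over the gauges and averaging over the environment gives

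$$\mathbb EK_N(x,y)\le2\tau^2+136\tau^{-6}\Lambda.$$

If $0<\Lambda\le1$, take $\tau=\Lambda^{1/8}$. If $\Lambda=0$, let $\tau\to0$. If $\Lambda>1$, use $K_N\le1$. ∎

The passage from $K_N$ to localization uses standard arguments; compare [AW].

**Lemma 6.**

1. *We have $\mathbb EQ_I(x,y)\le\liminf_{N\to\infty}\sum_z\big(\mathbb EK_N(x,z)\big)^{1/2}\big(\mathbb EK_N(z,y)\big)^{1/2}$, where $z$ runs over the sites of $H_N$.*
2. *If $\sum_y\mathbb EQ_I(x,y)<\infty$ for all $x$, then the spectrum in $I$ is almost surely pure point.*
3. *If $\mathbb EQ_I(x,y)\le Ce^{-\gamma|x-y|}$ for all $x,y$, then almost surely all eigenfunctions with eigenvalue in $I$ decay exponentially.*

*Proof.* (1) Insert $1=\sum_z\psi(z)^2$ and use Cauchy–Schwarz:

$$\sum_\psi|\psi(x)\psi(y)|=\sum_z\sum_\psi|\psi(x)\psi(z)|\,|\psi(z)\psi(y)|\le\sum_zK_N(x,z)^{1/2}K_N(z,y)^{1/2}.$$

The left side dominates the correlator of $H_N$. The finitely supported vectors form a core for $H$, so $H_N\to H$ in the strong resolvent sense. The quantity $Q_I(x,y)$ is the total variation of a spectral measure on the open set $I$, so it can be computed with $f\in C_c(I)$. It is therefore at most the lower limit of the correlators of $H_N$. Now apply Fatou's lemma and Cauchy–Schwarz.

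(2) Almost surely $\sum_yQ_I(x,y)^2<\infty$ for all $x$. The orbit $\{e^{-itH}\mathbf 1_I(H)e_x:t\in\mathbb R\}$ is then precompact. By the RAGE theorem, $\mathbf 1_I(H)e_x$ lies in the pure point subspace.

(3) Almost surely $\sum_ye^{\gamma|x-y|/2}Q_I(x,y)<\infty$ for all $x$. Hence $\mathbf 1_{\{E\}}(H)e_x$ decays exponentially for every $E\in I$. As $x$ runs over layers $0$ and $1$, these vectors span the eigenspace, because an element of the eigenspace orthogonal to them vanishes on both layers. ∎

## 4. The line

**Proposition 7.** *On the line, let $L\ge\max(1,b-a)$ and $\kappa=1/(150L)$. Then*

$$\mathbb E\,\Delta_{a,b}(\kappa)\le2\exp\Big(-2^{-12}\sum_{a<j<b}w_j\Big).$$

*Proof.* Let $J$ consist of either the even or the odd integers in $(a,b)$, chosen so that $\sum_{j\in J}w_j\ge\frac12\sum_{a<j<b}w_j$. The pairs $\{j,j+1\}$, $j\in J$, are disjoint subsets of $\{a+1,\dots,b\}$. Fix the environment and put

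$$s_i=\min(1,d_i)=d_i/D_i,\qquad u_j=\min(s_j,s_{j+1}),\qquad q=\sum_{j\in J}u_j^2.$$

Discard the pairs with $u_j=0$. We will show that every $\kappa$-coherent set $\mathcal C$ has probability at most $2e^{-q/1024}$.

**Step 1: a bounded test function.** Let $F$ be the odd function with $F(t)=t$ on $[0,2]$, $F(t)=(6-t)/2$ on $[2,6]$, and $F(t)=0$ for $t\ge6$. Then $|F|\le2$, and all slopes of $F$ are at least $-1/2$.

For nonzero $v=(v_1,v_2)\in\mathbb R^2$, put $\Phi(v)=F(v_2/v_1)$, with $\Phi(v)=0$ if $v_1=0$. The function $\vartheta\mapsto F(\tan\vartheta)$ is $\frac{37}2$-Lipschitz. The angle between two lines is at most $\pi/2$ times its sine. Hence

$$|\Phi(v)-\Phi(v')|\le30\,\frac{|\omega(v,v')|}{|v|\,|v'|}.\tag{4}$$

**Step 2: a sum that is large on $\mathcal C$.** Let $i$ belong to the pair $\{j,j+1\}$. Write $i^*$ for its partner and $i^\circ$ for its other neighbour. For $\varepsilon\in\mathcal C$ and $\psi=\psi^\varepsilon$, define

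$$v_i^\varepsilon=\big(D_i^{1/2}\psi_i,\ D_i^{-1/2}\psi_{i^*}\big),\qquad\tilde v_i^\varepsilon=\big(D_i^{1/2}\psi_i,\ D_i^{-1/2}(\psi_{i^*}+\varepsilon_id_i\psi_i)\big).$$

The length of $v_i^\varepsilon$ equals $r_{j,\mu}(\psi)$ for one of the two gauges at cut $j$. The vector $\tilde v_i^\varepsilon$ is the image of $v_i^\varepsilon$ under the shear $(v_1,v_2)\mapsto(v_1,v_2+\varepsilon_is_iv_1)$. Since $s_i\le1$,

$$|v_i^\varepsilon|\ge r_{[a,b]}(\psi),\qquad|\tilde v_i^\varepsilon|\ge\tfrac12r_{[a,b]}(\psi).\tag{5}$$

Put $c_i=u_j^2/s_i$, so that $c_i\le u_j\le1$, and set

$$Y_i=c_i\,\varepsilon_i\big(\Phi(\tilde v_i^\varepsilon)-\Phi(v_i^\varepsilon)\big).$$

The shear changes the argument of $F$ by $\varepsilon_is_i$, so $Y_i\ge-u_j^2/2$. This also holds when $\psi_i=0$, since then $Y_i=0$.

At least one site $i$ of the pair has $|\psi_i|\ge|\psi_{i^*}|$. For that site $\psi_i\neq0$, and both arguments of $F$ lie in $[-2,2]$. Hence $Y_i=u_j^2$. Summing over all paired sites,

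$$\sum_iY_i\ge q/2\quad\text{on }\mathcal C.\tag{6}$$

**Step 3: prediction from both sides.** Let $\varepsilon,\varepsilon'\in\mathcal C$ have eigenpairs $(\psi,E)$ and $(\psi',E')$. Removing $i$ splits the sites into two sides, one containing $i^*$ and one containing $i^\circ$.

If $\varepsilon$ and $\varepsilon'$ agree on the side containing $i^*$, then (1) gives $|\omega(v_i^\varepsilon,v_i^{\varepsilon'})|\le|E-E'|$. By (3), (4) and (5),

$$|\Phi(v_i^\varepsilon)-\Phi(v_i^{\varepsilon'})|\le30\kappa.$$

Suppose instead that they agree on the side containing $i^\circ$. The eigenvalue equation reads $\psi_{i^*}+\varepsilon_id_i\psi_i=(E-\bar V_i)\psi_i-\psi_{i^\circ}$. Together with (1), it gives

$$\omega(\tilde v_i^\varepsilon,\tilde v_i^{\varepsilon'})=(E'-E)\psi_i\psi'_i-(\psi_i\psi'_{i^\circ}-\psi_{i^\circ}\psi'_i)=(E'-E)\sum_l\psi_l\psi'_l,$$

where $l$ runs over $i$ and the side containing $i^\circ$. The absolute value is at most $|E-E'|$. By (3), (4) and (5),

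$$|\Phi(\tilde v_i^\varepsilon)-\Phi(\tilde v_i^{\varepsilon'})|\le120\kappa.$$

Thus one of the two terms $-c_i\Phi(v_i^\varepsilon)$ and $c_i\Phi(\tilde v_i^\varepsilon)$ is nearly determined by the signs to the left of $i$. The other is nearly determined by the signs to the right.

For each configuration on the relevant side, choose one element of $\mathcal C$ that extends it, and evaluate the term at that element. If there is no such element, use the value $0$. This defines functions $f_i(\varepsilon_{<i})$ and $g_i(\varepsilon_{>i})$ for *all* sign configurations on $a+1,\dots,b$. They satisfy $|f_i|,|g_i|\le2u_j$, and

$$|Y_i-\varepsilon_i(f_i+g_i)|\le150\kappa=1/L\quad\text{on }\mathcal C.$$

**Step 4: two martingales.** There are at most $L$ paired sites. By (6),

$$\sum_i\varepsilon_if_i(\varepsilon_{<i})+\sum_i\varepsilon_ig_i(\varepsilon_{>i})\ge q/2-1\quad\text{on }\mathcal C.$$

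The first sum is a martingale when the signs are revealed from left to right. The second is a martingale when they are revealed from right to left. For each, the squared bounds on the increments sum to at most $8q$.

If $q\ge4$, then at each point of $\mathcal C$ one of the two sums is at least $q/8$. Azuma's inequality bounds the probability of $\mathcal C$ by $2e^{-q/1024}$. For $q<4$ this bound is trivial.

Finally, the variables $u_j^2\in[0,1]$, $j\in J$, are independent and have means $w_j$. Since $\mathbb Ee^{-u_j^2/1024}\le1-w_j/2048\le e^{-w_j/2048}$, the proposition follows. ∎

**Proof of Theorem 1.** Let $m<n$ and $S=S(m,n)$. Let $\ell\ge m$ be the least integer with $\sum_{j=m}^{\ell}w_j\ge S/2$. Since $w_j\le1$, both $\sum_{m<j<\ell}w_j$ and $\sum_{\ell<j<n-1}w_j$ are at least $S/2-2$. Propositions 5 and 7, with $L=n-m$, give

$$\mathbb EK_N(m,n)\le C\big(L^3e^{-2^{-13}S}\big)^{1/4}\le C\langle m-n\rangle e^{-4cS(m,n)},\qquad c=2^{-17}.$$

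The final bound also holds for $m\ge n$, by symmetry and because $K_N\le1$. By Lemma 6(1),

$$\mathbb EQ(m,n)\le C\sum_p\langle m-p\rangle^{1/2}\langle p-n\rangle^{1/2}e^{-2c(S(m,p)+S(p,n))}.$$

Now use $\langle p-n\rangle\le\langle m-p\rangle\langle m-n\rangle$ and

$$2\big(S(m,p)+S(p,n)\big)\ge S(m,p)+S(m,n).$$

This proves the inequality in the theorem.

If $Z_0<\infty$, then every $Z_m$ is finite, because $|S(m,p)-S(0,p)|\le|m|$. Hence $\sum_n\mathbb EQ(m,n)\le CZ_m^2<\infty$, and Lemma 6(2) applies. If $\inf_jw_j>0$, then $\sup_mZ_m<\infty$, the bound is exponential, and Lemma 6(3) applies. ∎

## 5. Strips

A subspace of $\mathbb R^{2W}$ is *Lagrangian* if it has dimension $W$ and $\omega$ vanishes on it. The set $\mathrm{Lag}$ of these subspaces is compact.

Fix $R_1\ge\delta>0$. Let $\mathcal K$ be the compact set of pairs $(B,d)$, where $B$ is a real symmetric $W\times W$ matrix with $\|B\|\le R_1$ and $d\in[\delta,R_1]^W$. For $\theta=(B_j,d_j)_{j\in\mathbb Z}\in\Theta:=\mathcal K^{\mathbb Z}$ and signs $\varepsilon$, put

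$$T_j=\begin{pmatrix}B_j-\operatorname{diag}(d_{j,i}\varepsilon_{j,i})_{i\le W}&-1\\1&0\end{pmatrix},\qquad g_n=T_n\cdots T_1.$$

These matrices preserve $\omega$. The following statement concerns bounded matrices only. It is proved in Section 6.

**Proposition 8.** *There is $t\ge1$ such that, for every $\theta\in\Theta$ and every $X\in\mathrm{Lag}$, each of the events*

$$\{|g_tv|\ge4|v|\text{ for all }v\in X\},\qquad\{|g_t^{-1}v|\ge4|v|\text{ for all }v\in X\}$$

*has probability at least $3/4$ under fair signs.*

**Lemma 9.** *For every $\eta>0$ there is $\kappa>0$ with the following property. If $G$ is a finite set of unit vectors with $|\omega(v,v')|\le\kappa$ for all $v,v'\in G$, then $G$ lies within distance $\eta$ of a single Lagrangian subspace.*

*Proof.* Otherwise take counterexamples $G_n$ with $\kappa=1/n$, and pass to a subsequential Hausdorff limit. The form $\omega$ vanishes on the span of the limit set, so that span is contained in a Lagrangian subspace. For large $n$ in the subsequence, $G_n$ is within $\eta$ of it. This is a contradiction. ∎

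**Proposition 10.** *Under the hypotheses of Theorem 2, and for bounded $I$, there are $\kappa\in(0,1]$ and $C,c_1>0$ such that $\mathbb E\Delta_{a,b}(\kappa)\le Ce^{-c_1(b-a)}$ for all $a\le b$.*

*Proof.* Take $t$ from Proposition 8 with $R_1=2R+\sup_{E\in I}|E|$. The layers $a+1,\dots,b$ contain $\lfloor(b-a)/t\rfloor$ disjoint blocks of $t$ consecutive layers. Call a block *tame* if all its sites satisfy $|\bar V_x|\le R$ and $\delta\le d_x\le R$. The blocks are tame independently, each with probability at least $\rho^{Wt}$. Fix the environment, and let $q$ be the number of tame blocks.

Consider a tame block with layers $j+1,\dots,j+t$. Its transfer matrix $g(E)$ sends $\Psi_j$ to $\Psi_{j+t}$ for solutions at energy $E$, and depends only on the signs in the block. For $E\in I$, it has the form in Proposition 8, with $B_l=E-A_l-\operatorname{diag}(\bar V_{l,i})_{i\le W}$. There is a deterministic $\Gamma\ge1$ that bounds the norms of $g(E)^{\pm1}$ and of their derivatives in $E\in I$, for all tame blocks. Put $\eta=1/(4+\Gamma)$, and choose $\kappa\le1/\Gamma$ as in Lemma 9.

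Let $\mathcal C$ be a nonempty $\kappa$-coherent set, and fix one of its energies $E_0$. By (3), $|E^\varepsilon-E_0|\le\kappa$ on $\mathcal C$. Put $z_l^\varepsilon=\Psi_l^\varepsilon/|\Psi_l^\varepsilon|$. By (1) and (3),

$$|\omega(z_l^\varepsilon,z_l^{\varepsilon'})|\le\kappa$$

whenever $l\in[a,b]$ and $\varepsilon,\varepsilon'\in\mathcal C$ agree on one side of cut $l$.

For each tame block, Lemma 9 therefore gives two Lagrangian subspaces:

* $X$, depending only on the signs in layers $\le j$, with $\operatorname{dist}(z_j^\varepsilon,X)\le\eta$ for $\varepsilon\in\mathcal C$;
* $Y$, depending only on the signs in layers $>j+t$, with $\operatorname{dist}(z_{j+t}^\varepsilon,Y)\le\eta$ for $\varepsilon\in\mathcal C$.

Define them arbitrarily on partial configurations that have no extension in $\mathcal C$.

Say that the block *fails forward* if $|g(E_0)v|<4|v|$ for some $v\in X$. Say that it *fails backward* if $|g(E_0)^{-1}v|<4|v|$ for some $v\in Y$. If $\varepsilon\in\mathcal C$ and the block does not fail forward, then

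$$\frac{|\Psi^\varepsilon_{j+t}|}{|\Psi^\varepsilon_j|}=|g(E^\varepsilon)z_j^\varepsilon|\ge4(1-\eta)-\Gamma\eta-\Gamma\kappa\ge2.$$

If it does not fail backward, the reciprocal ratio is at least $2$ in the same way. These conclusions are incompatible. So on $\mathcal C$, every tame block fails in at least one direction.

By Proposition 8, a forward failure has conditional probability at most $1/4$ given the signs to the left of the block. It is determined by those signs and the signs in the block. Azuma's inequality bounds the probability of at least $q/2$ forward failures by $e^{-q/32}$. Revealing the signs from right to left gives the same bound for backward failures. Thus $\Delta_{a,b}(\kappa)\le2e^{-q/32}$. Averaging over the environment gives

$$\mathbb E\Delta_{a,b}(\kappa)\le2\big(1-\rho^{Wt}(1-e^{-1/32})\big)^{\lfloor(b-a)/t\rfloor}.\qquad∎$$

**Proof of Theorem 2.** Apply Proposition 5 with $\ell=\lfloor(m+n-1)/2\rfloor$, together with Proposition 10. This gives $\mathbb EK_N(x,y)\le Ce^{-c_2|x-y|}$ for some $c_2>0$, uniformly in $N$. Lemma 6(1) gives the bound on $\mathbb EQ_I$. Finally, apply Lemma 6(2) and (3) to $I=(-k,k)$ for every integer $k\ge1$. ∎

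## 6. Proof of Proposition 8

We use Oseledets' theorem and the following result.

**Ledrappier's theorem** ([L]; see also [AV]). *Let $\sigma$ be an invertible ergodic measure-preserving transformation of a standard probability space. Let $\mathcal B_0$ be a sub-$\sigma$-algebra with $\sigma^{-1}\mathcal B_0\subset\mathcal B_0$, whose translates generate the whole $\sigma$-algebra modulo null sets. Let $M$ be a $\mathcal B_0$-measurable map into $GL(k,\mathbb R)$, with $M$ and $M^{-1}$ bounded. Suppose that all Lyapunov exponents of $M$ over $\sigma$ are equal. Then every measurable family $(m_\zeta)$ of probability measures on the projective space of $\mathbb R^k$ that satisfies $M(\zeta)_*m_\zeta=m_{\sigma\zeta}$ almost surely is $\mathcal B_0$-measurable modulo null sets.*

Let $\beta$ be the law of the signs. Write $\zeta=(\theta,\varepsilon)$, and let $\sigma$ be the shift by one layer. We identify $v\in\mathbb R^{2W}$ with the solution whose data at cut $0$ is $(\psi_1,\psi_0)=v$.

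Fix a site $x=(1,i)$. Let $\chi(v)$ be the value of the solution at $x$, that is, the $i$th coordinate of $v$. Let $\zeta'$ be $\zeta$ with the sign at $x$ reversed; this operation preserves $\beta$. With $T=T_1(\zeta)$, $T'=T_1(\zeta')$ and $s=2\varepsilon_xd_x\ne0$, we have

$$T'v=Tv+s\chi(v)(e_i,0),\qquad\omega(Tu,T'v)=\omega(u,v)-s\chi(u)\chi(v).\tag{7}$$

**Lemma 11.** *For every shift-invariant probability measure $\pi$ on $\Theta$, the cocycle $g_n$ has no zero Lyapunov exponent at $(\pi\otimes\beta)$-almost every point.*

*Proof.* By ergodic decomposition we may assume that $\pi$ is ergodic. Then $\pi\otimes\beta$ is ergodic, because $\beta$ is mixing. Let

$$\mathbb R^{2W}=\mathcal E^u\oplus\mathcal E^c\oplus\mathcal E^s$$

be the Oseledets splitting into positive, zero and negative exponents. Put $\mathcal E^{cu}=\mathcal E^c\oplus\mathcal E^u$ and $\mathcal E^{cs}=\mathcal E^c\oplus\mathcal E^s$. Since $\omega$ is conserved, $\mathcal E^c$ is $\omega$-orthogonal to $\mathcal E^u\oplus\mathcal E^s$. Hence $\omega$ is nondegenerate on $\mathcal E^c$.

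The spaces $\mathcal E^s$ and $\mathcal E^{cs}$ are defined by forward growth rates, so they depend only on $(\theta,\varepsilon_{\ge1})$. Likewise, $\mathcal E^u$ and $\mathcal E^{cu}$ depend only on $(\theta,\varepsilon_{\le0})$.

Suppose that $\mathcal E^c\ne0$. By the Markov–Kakutani theorem, there is a measurable family of probability measures $m_\zeta$ on the projective space of $\mathcal E^c(\zeta)$ with $T_*m_\zeta=m_{\sigma\zeta}$.

Choose an orthonormal frame of $\mathcal E^{cs}/\mathcal E^s$ that depends measurably on $(\theta,\varepsilon_{\ge1})$. In this frame, the induced cocycle is a function of $(\theta,\varepsilon_{\ge1})$. It is bounded with bounded inverse, and all its exponents vanish. By Ledrappier's theorem, the image of $m_\zeta$ in the projective space of $\mathcal E^{cs}/\mathcal E^s$ depends only on $(\theta,\varepsilon_{\ge1})$. Applying the theorem to the inverse cocycle over $\sigma^{-1}$, the image in the projective space of $\mathcal E^{cu}/\mathcal E^u$ depends only on $(\theta,\varepsilon_{\le0})$.

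The points $\zeta$ and $\zeta'$ share $\mathcal E^u$ and $\mathcal E^{cu}$. The points $\sigma\zeta$ and $\sigma\zeta'$ share $\mathcal E^s$ and $\mathcal E^{cs}$. So there are unique linear isomorphisms

$$h_-:\mathcal E^c(\zeta)\to\mathcal E^c(\zeta'),\qquad h_+:\mathcal E^c(\sigma\zeta)\to\mathcal E^c(\sigma\zeta')$$

with $h_-v-v\in\mathcal E^u(\zeta)$ and $h_+v-v\in\mathcal E^s(\sigma\zeta)$. By the previous paragraph, almost surely $h_-$ carries $m_\zeta$ to $m_{\zeta'}$, and $h_+$ carries $m_{\sigma\zeta}$ to $m_{\sigma\zeta'}$. Therefore

$$h=T^{-1}h_+^{-1}T'h_-$$

is an automorphism of $\mathcal E^c(\zeta)$ that preserves $m_\zeta$.

We now compute $h$. For $u,v\in\mathcal E^c(\zeta)$, orthogonality and (7) give

$$\omega(u,hv)=\omega(Tu,T'h_-v)=\omega(u,v)-s\chi(u)\chi(h_-v).\tag{8}$$

A solution that vanishes at $x$ solves the equations for both $\zeta$ and $\zeta'$. Hence $\mathcal E^c(\zeta)\cap\ker\chi=\mathcal E^c(\zeta')\cap\ker\chi$, and $h_-$ is the identity on this subspace. The functionals $\chi$ and $\chi\circ h_-$ thus have the same kernel in $\mathcal E^c(\zeta)$. So $\chi\circ h_-=c'\chi$ there, for some $c'\ne0$.

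Suppose that $\chi$ is not identically zero on $\mathcal E^c(\zeta)$. Let $z\in\mathcal E^c(\zeta)$ be the nonzero vector with $\omega(u,z)=\chi(u)$ for all $u\in\mathcal E^c(\zeta)$. Then $\chi(z)=0$, and (8) gives

$$h^nv=v-nsc'\chi(v)z.$$

If $\chi(v)\ne0$, the lines $[h^nv]$ converge to $[z]\neq[v]$. By Poincaré recurrence, $m_\zeta$ is carried by the lines in $\ker\chi$. The same conclusion is trivial if $\chi$ vanishes on $\mathcal E^c(\zeta)$.

This holds for every site of layer $1$. So $m_\zeta$-almost every line consists of solutions with $\psi_1=0$. Applying this at $\sigma\zeta$ shows that they also have $\psi_2=0$. Such solutions are zero, which is a contradiction. ∎

For $X\in\mathrm{Lag}$, write $\mathfrak m(g|X)=\min\{|gv|:v\in X,\ |v|=1\}$. On the compact space $\Theta\times\mathrm{Lag}$, consider the Markov chain

$$(\theta,X)\mapsto(\sigma\theta,T_1X),$$

driven by a fresh layer of fair signs at each step. Its Markov operator $P$ preserves continuous functions.

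**Lemma 12.** *If $\nu$ is a $P$-stationary probability measure, then $(\nu\otimes\beta)$-almost surely*

$$\liminf_{n\to\infty}\frac1n\log\mathfrak m(g_n|X)>0.$$

*Proof.* The marginal of $\nu$ on $\Theta$ is shift-invariant. By Lemma 11, almost surely $\mathbb R^{2W}=\mathcal E^u\oplus\mathcal E^s$. The form $\omega$ vanishes on each summand, so $\mathcal E^s$ is Lagrangian. We first show that $k:=\dim(X\cap\mathcal E^s)$ is almost surely zero.

The map $(\theta,X,\varepsilon_{\ge1})\mapsto(\sigma\theta,T_1X,\varepsilon_{\ge2})$ preserves the measure, and $k$ is invariant under it. By invariance, the $L^1$ distance between $k$ and its conditional expectation given $\theta$, $X$ and the first $n$ layers of signs does not depend on $n\ge0$. By martingale convergence, this distance tends to zero. Hence $k$ is almost surely a function of $(\theta,X)$ alone. In particular, reversing one sign almost surely leaves $k$ unchanged.

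Suppose that $k>0$ with positive probability. A nonzero solution cannot vanish on both layers $1$ and $2$. By stationarity, there is then a site $x$ of layer $1$ such that, with positive probability, some $u\in X\cap\mathcal E^s(\zeta)$ has $\chi(u)\ne0$.

On this event, let $v\in X\cap\mathcal E^s(\zeta')$. Both $Tu$ and $T'v$ lie in the Lagrangian subspace $\mathcal E^s(\sigma\zeta)=\mathcal E^s(\sigma\zeta')$. Also $\omega(u,v)=0$, since $X$ is Lagrangian. So (7) gives $\chi(v)=0$. Then $Tv=T'v$, and $v\in\mathcal E^s(\zeta)$. We have shown that

$$X\cap\mathcal E^s(\zeta')\subset X\cap\mathcal E^s(\zeta)\cap\ker\chi.$$

Thus reversing the sign at $x$ lowers $k$ with positive probability, a contradiction.

Hence $X$ and $\mathcal E^s$ are almost surely transverse Lagrangian subspaces, and $\omega$ pairs them nondegenerately. There is therefore a random $c_0>0$ such that every unit vector $v\in X$ has a unit vector $y\in\mathcal E^s$ with $|\omega(v,y)|\ge c_0$. Conservation of the pairing gives

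$$c_0\le|\omega(g_nv,g_ny)|\le|g_nv|\;\big\|g_n|_{\mathcal E^s}\big\|.$$

The last factor decays exponentially, which proves the lemma. ∎

**Proof of Proposition 8.** Put $\varphi_n(\theta,X)=\int\log\mathfrak m(g_n|X)\,d\beta$. This function is continuous, and $|\log\mathfrak m(g_n|X)|\le C_1n$ for a constant $C_1$. Since $\mathfrak m(g'g|X)\ge\mathfrak m(g'|gX)\,\mathfrak m(g|X)$,

$$\varphi_{n+k}\ge\varphi_n+P^n\varphi_k.$$

For $n\ge2k$, split $\{1,\dots,n\}$ into blocks of length $k$ and two end pieces of length less than $k$. Averaging over the $k$ possible offsets gives

$$\varphi_n\ge\frac1k\sum_{i=0}^{n-k}P^i\varphi_k-2C_1k.\tag{9}$$

We claim that some $\varphi_n$ is everywhere positive. Otherwise choose, for each $n$, a point $z_n$ with $\varphi_n(z_n)\le0$. Let $\nu$ be a weak limit point of the measures $\frac1n\sum_{i<n}\delta_{z_n}P^i$. Then $\nu$ is stationary. Evaluate (9) at $z_n$, divide by $n$, and pass to the limit. This gives $\int\varphi_k\,d\nu\le0$ for every $k$. But Lemma 12 and Fatou's lemma give $\liminf_k\frac1k\int\varphi_k\,d\nu>0$. This contradiction proves the claim.

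Fix such an $n$. By compactness, $\min\varphi_n>0$. For every $\theta$ and $X$,

$$\log\mathfrak m(g_{kn}|X)\ge\sum_{l=0}^{k-1}\log\mathfrak m\big(T_{(l+1)n}\cdots T_{ln+1}\,\big|\,g_{ln}X\big).$$

Each term is bounded in absolute value by $C_1n$. Its conditional mean, given the earlier signs, is at least $\min\varphi_n$. By Azuma's inequality, for large $k$ the sum exceeds $\log4$ with probability at least $3/4$, uniformly in $\theta$ and $X$. Taking $t=kn$ proves the assertion about $g_t$.

For the inverse, let $\mathsf J(v_1,v_2)=(v_2,v_1)$. This isometry maps Lagrangian subspaces to Lagrangian subspaces, and $T_j^{-1}=\mathsf JT_j\mathsf J$. Hence $g_t^{-1}=\mathsf JT_1\cdots T_t\mathsf J$. Apply the assertion just proved to the reversed sequence and to the subspace $\mathsf JX$. ∎
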